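\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pa}{\partial}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
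\DeclareMathOperator{\id}{id}

\begin{document}

\title{On a missing series of simple Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even $m\ge 2$ we construct a Lie $H$-coalgebra whose
convolution algebra with polynomial coefficients is a simple
$\ZZ$-graded Lie superalgebra of depth one and growth $m$. These
algebras disprove the conjectured classification of simple
$\ZZ$-graded Lie superalgebras of finite growth. Their completions
show that Kac's list of simple linearly compact Lie superalgebras is
incomplete. We also describe the finite simple Lie
pseudo-superalgebras in terms of simple linearly compact Lie
superalgebras.
\end{abstract}

\maketitle

\section{Introduction}

The simple $\ZZ$-graded Lie algebras of finite growth were classified
by Mathieu \cite{M}, who confirmed a conjecture of Kac \cite{K1}. For
Lie superalgebras the problem is open. The conjectured answer (cf.\
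\cite{KL}, \cite{GLS}) has four classes: finite-dimensional
superalgebras, loop superalgebras, superconformal algebras, and the
known superalgebras of polynomial vector fields. Recent work on the
third class can be found in \cite{CLY}.

The fourth class has been regarded as settled. In \cite{K2}, using
\cite{CK1} and \cite{CK2}, Kac gave a list of the simple
infinite-dimensional linearly compact Lie superalgebras, made of ten
series and five exceptional algebras. The fourth class consists of the
graded algebras of finite depth (up to reversing the gradation) whose
completions are in this list.

Here we show that the conjecture is false, and that the list itself is
incomplete. For every even $m\ge2$ we construct a simple $\ZZ$-graded
Lie superalgebra $\g(m)$ of depth one and growth $m$ (Section
\ref{sec:series}). Its completion is simple and is not isomorphic to
any algebra of the list (Section \ref{sec:comparison}). Since this
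contradicts a published theorem, we first give a small counterexample
that can be checked in a few lines (Example \ref{ex:B}). In Section
\ref{sec:deformations} we determine all subalgebras of $KO(m|m+1)$ with
the same associated graded algebra as $SKO(m|m+1;\beta)$. Besides the
deformation $SKO^\sim$ of \cite{CK1} there is exactly one more, namely
ours, for $m$ even and $\beta=1$. We do not prove that the list becomes
complete once the new series is added.

The starting point is the idea of Boyallian and Liberati \cite{BL1}
(see also \cite{BL2}) of replacing a Lie pseudoalgebra by its dual
$H$-coalgebra, and of recovering the associated Lie algebras by
convolution. In Section \ref{sec:duality} we use this duality to show
that the finite simple Lie pseudo-superalgebras correspond to simple
linearly compact Lie superalgebras with a suitable action of a Lie
algebra. One $H$-coalgebra then produces the graded algebra $\g(m)$,
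its completion, and a new finite simple pseudo-superalgebra.

Section \ref{sec:duality} extends the reductions made in \cite{BDK} for
pseudoalgebras and in \cite{FK} for conformal superalgebras, and it
adapts an argument of Guillemin \cite{G} and Blattner \cite{B}. The
construction closest to ours is that of $SKO^\sim$ in \cite{CK1}. The
use of closed half-densities comes from Khudaverdian \cite{Kh}, and
their normalization is a formal version of Moser's argument \cite{Mo}.

\section{Preliminaries on Lie superalgebras}\label{sec:prelim}

The base field is $\CC$. Subspaces, ideals and submodules of
superspaces are $\ZZ/2\ZZ$-graded, and the sign rule is understood in
tensor products. In this section we fix notation and recall the
algebras of \cite{K2} in the form that we need.

\subsection{Notation and basic facts}\label{sub:notation}
A linearly compact Lie superalgebra is the full dual $G=M^*$ of a Lie
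supercoalgebra $(M,\delta)$. Its closed ideals are the annihilators of
the subcoalgebras of $M$. It is \emph{simple} if it is not abelian and
its only closed ideals are $0$ and $G$. Continuous linear maps between
linearly compact spaces have closed images, and they are open if they
are surjective. We call a continuous operator on $M^*$
\emph{diagonalizable} if its transpose on $M$ is so. This property
passes to closed invariant subspaces and to the quotients by them.

Let $\OO_m=\CC[[x_1,\dots,x_m]]$, let $W_m$ be the Lie algebra of its
continuous derivations, and let $E=\sum_i x_i\pa_i$. The Cartan Lie
algebras $W_m$, $S_m$, $H_m$, $K_m$ are simple, and for $m\ge2$ the
algebra $W_m$ is not isomorphic to any other of them. Every continuous
automorphism $\theta$ of $W_m$ is induced by a change of variables
\cite{R}. In particular,
\begin{equation}\label{eq:rudakov}
\theta(E)=E+(\text{a vector field vanishing to order at least $2$ at
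the origin}).
\end{equation}

\subsection{The odd Laplacian}\label{sub:laplacian}
Fix $m\ge2$. Let $Y$ be a commutative associative unital algebra with
commuting derivations $\pa_1,\dots,\pa_m$. Consider the commutative
superalgebra
\[
P=Y\ot\CC[z^w\mid w\in\CC]\ot\Lambda(p_0,p_1,\dots,p_m),
\]
where $z$ is even and the $p_i$ are odd. We write $|f|$ for the parity
in $P$, and $\Pi=p_1\cdots p_m$. Give \emph{weight} $1$ to $z$ and to
each $p_i$, and let $P_\kappa$ be the subspace of weight $\kappa$. Put
\[
\pa_0=z\frac{\pa}{\pa z},\qquad
D=\sum_{i=0}^m\pa_i\frac{\pa}{\pa p_i}.
\]
Then $D^2=0$ and $DP_\kappa\subset P_{\kappa-1}$. With the opposite
parity, $P$ is a Lie superalgebra under the Schouten bracket
\begin{equation}\label{eq:schouten}
[f,g]=\sum_{i=0}^m\Big((-1)^{|f|+1}\frac{\pa f}{\pa p_i}\,\pa_ig
-\pa_if\,\frac{\pa g}{\pa p_i}\Big),
\end{equation}
and $P_1$ is a subalgebra. Regard the elements of $P$ as multiplication
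operators, and let $\rho_f=Df-(-1)^{|f|}fD$. The Leibniz rule gives the
first of the following identities between operators, and its commutator
with $D$ gives the second:
\begin{equation}\label{eq:rho}
[\rho_f,g]=(-1)^{|f|+1}[f,g],\qquad [\rho_f,\rho_g]=\rho_{[f,g]}.
\end{equation}

\begin{definition}
For an even invertible $\sigma\in P_\kappa$ with $D\sigma=0$, we set
\[
\fs'(\sigma)=\{f\in P_1\mid D(f\sigma)=0\},\qquad
\fs(\sigma)=\{f\in P_1\mid f\sigma\in DP\}.
\]
\end{definition}

Thus $\fs'(\sigma)$ consists of the $f\in P_1$ with $\rho_f\sigma=0$.

\begin{lemma}\label{lem:D}
(a) We have
$[\fs'(\sigma),\fs'(\sigma)]\subset\fs(\sigma)\subset\fs'(\sigma)$.

\noindent (b) For $w\neq0$, the elements of
$z^wY\ot\Lambda(p_0,\dots,p_m)$ killed by $D$ are precisely
\[
z^w\big(u-w^{-1}p_0Du\big)=w^{-1}D(p_0z^wu),\qquad
u\in Y\ot\Lambda(p_1,\dots,p_m).
\]

\noindent (c) If $Y=\OO_m$, then
$\ker D=DP\oplus\CC\,\Pi\oplus\CC\,p_0\Pi$.
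\end{lemma}

\begin{proof}
For $f,g\in\fs'(\sigma)$, the first identity in \eqref{eq:rho}, applied
to $\sigma$, gives $[f,g]\sigma=(-1)^{|f|+1}D(fg\sigma)$. This proves
(a). Part (b) follows from
\[
D\big(z^w(u+p_0v)\big)=z^w(Du+wv-p_0Dv),\qquad
u,v\in Y\ot\Lambda(p_1,\dots,p_m).
\]
For $w=0$ and $Y=\OO_m$ we get two copies of the formal de Rham
complex, written in terms of polyvector fields, with $\Pi$ in the role
of the constant function. So (c) follows from (b) and the Poincar\'e
lemma.
\end{proof}

\subsection{The list of Kac}\label{sub:list}
By \emph{the list} we mean the following simple linearly compact Lie
superalgebras (\cite{K2}; see also \cite{CaK}):
\begin{gather*}
W(a|b),\quad S(a|b),\quad H(a|b)\ (a\text{ even}),\quad
K(a|b)\ (a\text{ odd}),\\
HO(a|a),\quad SHO(a|a),\quad KO(a|a+1),\quad SKO(a|a+1;\beta),\\
SHO^\sim(a|a)\ (a\text{ even}),\quad SKO^\sim(a|a+1)\ (a\text{ odd}),\\
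E(1|6),\quad E(3|6),\quad E(3|8),\quad E(4|4),\quad E(5|10).
\end{gather*}
An algebra with label $(a|b)$ is a closed subalgebra of $W(a|b)$, the
superalgebra of formal vector fields in even variables $x_1,\dots,x_a$
and odd variables $\xi_1,\dots,\xi_b$.

Take $Y=\OO_m$ and write $\KK=P_1$. The substitution
\[
\xi_i=p_i/z,\qquad \tau=\sum_{i=1}^m x_i\xi_i-2p_0/z,\qquad
f=z\,g(x,\xi,\tau)
\]
identifies $\KK$ with the odd contact superalgebra $KO(m|m+1)$. For
$\kappa=m(1+\beta)/2$ it gives
\[
D(z^\kappa f)=z^\kappa\Big(\sum_i\pa_{x_i}\pa_{\xi_i}
+\Big(\sum_i(x_i\pa_{x_i}+\xi_i\pa_{\xi_i})-m\beta\Big)\pa_\tau\Big)g.
\]
The operator on the right is the $\beta$-divergence of \cite{K2}. By
definition, $SKO(m|m+1;\beta)$ is the derived algebra of its kernel
$\fs'(z^\kappa)$. It has codimension $1$ in this kernel if $\beta=1$ or
$\beta=(m-2)/m$, and it is the whole kernel otherwise. Comparing with
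Lemma \ref{lem:D}(a),(c), we obtain
\begin{equation}\label{eq:SKO}
SKO(m|m+1;\beta)=\fs(z^\kappa),\qquad \kappa=m(1+\beta)/2.
\end{equation}
In the same notation, $SKO^\sim(m|m+1)\simeq\fs(z^{m+1}+p_0\Pi)$ for
odd $m$.

Give \emph{order} $1$ to $x_i$ and $p_i$ for $i\ge1$, order $2$ to
$p_0$, and order $0$ to $z$. Both $D$ and the bracket lower the order
by $2$. Let $F^j\subset\KK$ be the closed span of the monomials of
order at least $j+2$. Then $[F^i,F^j]\subset F^{i+j}$. This is the
principal filtration of $\KK$.

\section{Duality and simple pseudo-superalgebras}\label{sec:duality}

In this section $\dd$ is a finite-dimensional Lie algebra and
$H=U(\dd)$, with antipode $S$. An $H$-module is \emph{finite} if it is
finitely generated.

A \emph{Lie $H$-pseudo-superalgebra} is a $\ZZ/2\ZZ$-graded $H$-module
$L$ with an even $H\ot H$-linear map $L\ot L\to(H\ot H)\ot_HL$,
$a\ot b\mapsto[a*b]$, satisfying the skew-commutativity and Jacobi
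axioms of \cite{BDK} with the sign rule. It is \emph{simple} if it is
not abelian and has no ideals other than $0$ and $L$.

A \emph{Lie $H$-coalgebra} \cite{BL1} is a $\ZZ/2\ZZ$-graded $H$-module
$C$ with a Lie supercoalgebra structure $\delta\colon C\to C\ot C$ that
is $H$-linear. We call it \emph{$H$-simple} if $\delta\ne0$ and it has
no $H$-stable subcoalgebras other than $0$ and $C$. If $Y$ is a
commutative algebra on which $\dd$ acts by derivations, the
\emph{convolution algebra} $\Hom_H(C,Y)$ is the Lie superalgebra with
bracket
\[
[\varphi,\psi]=\mathrm{mult}_Y\circ(\varphi\ot\psi)\circ\delta .
\]
For $Y=H^*$ it is the linearly compact Lie superalgebra $C^*$.

\begin{remark}\label{rem:constant}
Let $H=\CC[\pa_1,\dots,\pa_m]$, so that $H^*\simeq\OO_m$, and let $V$
be a finite-dimensional superspace. An $H$-linear map $\delta$ on
$C=H\ot V^*$ is the same as a product on $\OO_m\ot V=C^*$ given by
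bidifferential operators with constant coefficients. If this product is
a Lie superbracket, then $C$ is a Lie $H$-coalgebra, and $\Hom_H(C,Y)$
is $Y\ot V$ with the bracket given by the same formulas.
\end{remark}

For a finite $H$-module $V$, let $V^\vee=\Hom_H(V,H)$, with
$(h\varphi)(v)=\varphi(v)S(h)$. We recall the duality of
\cite[Theorem 4.5]{BL1}, in a form that does not require bases. If $L$
is a finite Lie pseudo-superalgebra, then $L^\vee$ is a Lie
$H$-coalgebra, with $\delta(\varphi)$ defined by
\begin{equation}\label{eq:dual1}
\delta(\varphi)(a\ot b)=(\id\ot_H\varphi)[a*b]\in H\ot H .
\end{equation}
If $C$ is a finite Lie $H$-coalgebra, then $C^\vee$ is a Lie
pseudo-superalgebra, with
\begin{equation}\label{eq:dual2}
[a*b]=(a\ot b)\circ\delta\in\Hom_H(C,H\ot H)\simeq(H\ot H)\ot_HC^\vee .
\end{equation}
These formulas make sense because finite modules are finitely presented
and $H\ot H$ is free over $H$. The axioms on one side are the
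transposes of those on the other, and the evaluation maps into the
double duals are homomorphisms.

Since $H$ is a noetherian domain, we have the following facts.
\begin{itemize}
\item[(T1)] A finite torsion-free module $V$ embeds in some $H^k$.
Hence $V^\vee$ separates the points of $V$. Moreover, $V\ot V'$ is
torsion-free for every module $V'$, because $H\ot V'$ is free.
\item[(T2)] If a submodule $I\subset V^\vee$ separates the points of
$V$, then $V^\vee/I$ is torsion. Indeed, a maximal independent subset
of $I$ also separates points.
\item[(T3)] A map $\varphi\colon V\to(H\ot H)\ot_HV'$ with
$\varphi(hv)=(1\ot h)\varphi(v)$ kills the torsion of $V$, because its
target is free over $1\ot H$. In particular, the torsion of a
pseudo-superalgebra is central (cf.\ \cite{BDK}).
\end{itemize}

\begin{proposition}\label{prop:bijection}
The map $C\mapsto[C^\vee,C^\vee]$ is a bijection between the
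isomorphism classes of finite torsion-free $H$-simple Lie
$H$-coalgebras and those of finite simple Lie $H$-pseudo-superalgebras.
It preserves the rank.
\end{proposition}

\begin{proof}
Let $C$ be such a coalgebra. Let $L_1\subset C^\vee$ be a subalgebra
that separates points, and let $I\neq0$ be an ideal of $L_1$. By
\eqref{eq:dual2}, the annihilator of $I$ in $C$ is a proper $H$-stable
subcoalgebra, so it is zero. By (T2) and (T3), $I$ has full rank and
contains $[L_1,L_1]$.

Taking $L_1=C^\vee$, we see that $L=[C^\vee,C^\vee]$ is the smallest
nonzero ideal of $C^\vee$, and that it separates points. Hence $[L,L]$
is a nonzero ideal of $C^\vee$, so $[L,L]=L$. Taking $L_1=L$, we see
that $L$ is simple.

Conversely, let $L$ be finite and simple. It is torsion-free by (T3).
Let $C'\ne0$ be an $H$-stable subcoalgebra of $L^\vee$. By
\eqref{eq:dual1}, its annihilator in $L$ is a proper ideal, so
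$L^\vee/C'$ is torsion by (T2). By (T1), the map
$L^\vee/C'\to L^\vee\ot(L^\vee/C')$ induced by $\delta$ vanishes. Using
skew-symmetry, we get $\delta(L^\vee)\subset C'\ot C'$.

Let $C(L)$ be the smallest subspace with
$\delta(L^\vee)\subset C(L)\ot C(L)$. It is a nonzero $H$-stable
subcoalgebra, and we have just seen that it is the smallest one. The
map $\delta$ does not vanish on it, since otherwise $\delta$ would
factor through a torsion module and would be zero. So $C(L)$ is
$H$-simple.

If $L=[C^\vee,C^\vee]$, then $C$ embeds in $L^\vee$, and therefore
$C=C(L)$. If $C=C(L)$, then $L$ is a subalgebra of $C^\vee$ with torsion
quotient. By (T3), $L$ acts trivially on $C^\vee/L$, so it is an ideal.
Being simple, it equals $[C^\vee,C^\vee]$.
\end{proof}

\begin{theorem}\label{th:triples}
The isomorphism classes of finite simple Lie $H$-pseudo-superalgebras
are in bijection with the following data: a subalgebra
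$\dd'\subset\dd$, and an isomorphism class of simple linearly compact
Lie superalgebras $G=M^*$ with an action of $\dd'$ by continuous even
derivations, such that $M$ is finite and torsion-free over
$H'=U(\dd')$. The pseudo-superalgebra attached to these data is the
derived algebra of $(H\ot_{H'}M)^\vee$.
\end{theorem}

\begin{proof}
Given the data, let $y_1,\dots,y_r$ be a basis of a complement of
$\dd'$ in $\dd$. The ordered divided monomials in the $y_i$ identify
the dual of the $H$-coalgebra $H\ot_{H'}M$ with
$G[[t]]=G[[t_1,\dots,t_r]]$. Since $[G,G]$ is dense in $G$, induction
on the degree in $t$ shows that a closed ideal of $G[[t]]$ that maps
onto $G$ is everything. Hence every nonzero subcoalgebra of
$H\ot_{H'}M$ contains $M$. So $H\ot_{H'}M$ is $H$-simple, and it
determines $M$ and its stabilizer $\dd'$. As $H$ is free over $H'$, the
module $H\ot_{H'}M$ is finite and torsion-free if and only if $M$ is.
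By Proposition \ref{prop:bijection}, it remains to show that every
finite $H$-simple $C$ is induced in this way.

First we find $M$. The map $\delta$ is injective, because its kernel is
an $H$-stable subcoalgebra. Let $C_0$ be a finite-dimensional subspace
generating $C$ over $H$, and let $C_{j+1}=C_j+\dd C_j$. There is a $c$
such that
\[
\delta(C_j)\subset\sum_{k+l=j+c}C_k\ot C_l\qquad\text{for all }j.
\]
Let $M'\neq0$ be any subcoalgebra, and let $j$ be minimal with
$M'\cap C_j\ne0$. The same inclusion holds for the induced filtration
of $M'$, so $2j\le j+c$. Thus every nonzero subcoalgebra meets $C_c$.
Choose $M'\ne0$ with $\dim(M'\cap C_c)$ minimal, and let $M$ be the
intersection of all subcoalgebras containing $M'\cap C_c$. Then $M$ is
a minimal nonzero subcoalgebra, and $G=M^*$ is simple.

Next, let $\psi$ be a homogeneous endomorphism of the irreducible
$G$-module $M$. Then
$\delta\psi=(1\ot\psi)\delta=(\psi\ot1)\delta$. If $\psi$ is odd, the
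operators $1\ot\psi$ and $\psi\ot1$ anticommute, so $\psi^2=0$ and
hence $\psi=0$. If $\psi$ is even, it preserves the finite-dimensional
span of the left tensor factors of any $\delta(v)$. So it has an
eigenvector, and it is a scalar.

Finally, let $\dd'$ be the stabilizer of $M$. The map
$H\ot_{H'}M\to C$ is onto, so $C^*$ is a closed subalgebra of $G[[t]]$
that maps onto $G$. The linear terms of the elements of
$M^\perp\subset C^*$ form a closed $G$-submodule of
$\bigoplus_iGt_i$. If it were proper, the previous paragraph would give
scalars $c_i$, not all zero, with $(\sum_ic_iy_i)M\subset M$, contrary
to the definition of $\dd'$. Therefore all elements of $G$ and of the
$Gt_i$ are lowest terms of elements of $C^*$. Taking brackets, and
using again that $[G,G]$ is dense, we get $C^*=G[[t]]$. Hence
$C=H\ot_{H'}M$.
\end{proof}

\section{A new series of convolution algebras}\label{sec:series}

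From now on $H=\CC[\pa_1,\dots,\pa_m]$, and $m\ge2$ is even unless we
say otherwise. We begin with an $H$-coalgebra of rank four, described
through its convolution algebra as in Remark \ref{rem:constant}.

\begin{example}\label{ex:B}
Let $B$ be a $2\times2$ matrix with $\tr B=1$. Put
$\omega=dx_1\wedge dx_2$ and $\varepsilon(u,v)=u_1v_2-u_2v_1$. Let
$G_B$ have even part $W_2$ and odd part $\OO_2\ot\CC^2$. For
$X\in W_2$ and odd $u,v$, define
\[
[X,u]=X(u)-(\dv X)Bu,\qquad
\iota_{[u,v]}\omega=\alpha(u,v):=\varepsilon(Bu,dv)+\varepsilon(Bv,du).
\]
The first formula is an action of $W_2$, because the divergence is a
cocycle. From
$\varepsilon(Bu,v)+\varepsilon(u,Bv)=\varepsilon(u,v)$ and the
skew-symmetry of $\varepsilon$ we get
\[
\alpha([X,u],v)+\alpha(u,[X,v])=(L_X-\dv X)\,\alpha(u,v)
=\iota_{[X,[u,v]]}\omega ,
\]
where $L_X$ is the Lie derivative. Now let $Z=\frac12[u,u]$ and
$du_1\wedge du_2=J\omega$. Then
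$\iota_Z\omega=(Bu)_1du_2-(Bu)_2du_1$. Applying $d$ gives $\dv Z=J$,
and multiplying by $du_i$ gives $Z(u)=JBu$. Hence $[Z,u]=0$, and $G_B$
is a Lie superalgebra.

Suppose that $B$ is invertible. Since
$\alpha(u,x_1v)-x_1\alpha(u,v)=\varepsilon(Bu,v)\,dx_1$, a nonzero
closed ideal meets $W_2$. It then contains $W_2$, and also the image
of $\ad\pa_1$, which is everything. So $G_B$ is simple. We shall see in
Theorem \ref{th:main} that $G_B$ is not in the list when
\begin{equation}\label{eq:jordan}
B=\begin{pmatrix}1/2&1\\0&1/2\end{pmatrix}.
\end{equation}
\end{example}

For the general construction, let $Y$ be as in Section
\ref{sub:laplacian}, and take
\[
\sigma=z^m+\Pi\in P_m .
\]
This element is even because $m$ is even. It satisfies $D\sigma=0$ and
$\sigma^{-1}=z^{-m}(1-z^{-m}\Pi)$. For $u\in Y\ot\Lambda^r(p_1,\dots,p_m)$,
$0\le r\le m$, put
\begin{equation}\label{eq:fu}
f_u=(1-z^{-m}\Pi)\,z^{1-r}\Big(u-\frac{p_0Du}{m+1-r}\Big),
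\end{equation}
and extend this definition by linearity.

\begin{proposition}\label{prop:Cm}
The map $u\mapsto f_u$ is a bijection from
$Y\ot\Lambda(p_1,\dots,p_m)$ onto $\fs(\sigma)$. There is a Lie
$H$-coalgebra $R_m$, free of rank $2^m$, such that
$\fs(\sigma)\simeq\Hom_H(R_m,Y)$ for every $Y$.
\end{proposition}

\begin{proof}
There are only $m+1$ odd variables, so every monomial of $P_{m+2}$
contains $z$ with exponent at least $1$. By Lemma \ref{lem:D}(b),
$DP_{m+2}$ consists of the elements of $P_{m+1}\cap\ker D$ with no term
in $Yp_0\Pi$, and these are exactly the elements $f_u\sigma$. We
recover $u$ from $f_u\sigma$ by setting $p_0=0$ and $z=1$. This proves
the first claim. It also shows that the bracket, written in terms of
$u$, is given by bidifferential operators with constant coefficients
independent of $Y$. Now apply Remark \ref{rem:constant}.
\end{proof}

\begin{definition}
We set
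\[
\g(m)=\Hom_H(R_m,\CC[x_1,\dots,x_m]),\qquad
\hg(m)=\Hom_H(R_m,\OO_m)=R_m^* .
\]
\end{definition}

We regard both as subalgebras of $\KK$, and we identify a vector field
$\sum_iX_i\pa_i$ with $\sum_iX_ip_i$. Let
\[
h=E-p_0,\qquad N=z^{-m}p_0\Pi .
\]
Then $f_E=h+N$. Also $h\sigma=z^mh-p_0\Pi$ is killed by $D$, but it
contains the monomial $p_0\Pi$. Therefore
\begin{equation}\label{eq:h}
h\in\fs'(\sigma),\qquad h\notin\fs(\sigma).
\end{equation}

For $I\subset\{1,\dots,m\}$, let $p_I$ be the ordered product of the
$p_i$ with $i\in I$. By \eqref{eq:schouten}, a monomial
$x^\alpha z^wp_0^\epsilon p_I\in\KK$ is an eigenvector of $\ad h$ with
eigenvalue
\begin{equation}\label{eq:eigen}
|\alpha|-w-|I|=|\alpha|+\epsilon-1 .
\end{equation}
In particular, $f_u$ has eigenvalue $|\alpha|-1$ for $u=x^\alpha p_I$.
So the eigenspaces of $\ad h$ give a $\ZZ$-gradation of depth one and
growth $m$:
\begin{equation}\label{eq:grading}
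\g(m)=\bigoplus_{j\ge-1}\g_j,\qquad \hg(m)=\prod_{j\ge-1}\g_j,\qquad
\dim\g_j=2^m\binom{j+m}{m-1}.
\end{equation}

\begin{theorem}\label{th:simple}
The Lie superalgebra $\g(m)$ is simple, and $\hg(m)$ is a simple
linearly compact Lie superalgebra.
\end{theorem}

\begin{proof}
Put $g_I=z^{1-|I|}p_I$. By \eqref{eq:fu}, $f_{p_I}=g_I$ for
$I\neq\emptyset$, and $f_1=z-z^{1-m}\Pi$. So the $g_I$ form a basis of
$\g_{-1}$. From \eqref{eq:schouten} we obtain, for $1\le i\le m$,
\begin{gather}
\ad p_i=\pa_i,\qquad [f_E,z]=-z+z^{1-m}\Pi,\qquad [f_{x_i},z]=0,
\label{eq:br1}\\
[f_{x_i},g_I]=\pm g_{I\setminus\{i\}}\qquad(i\in I,\ |I|\ge2).
\label{eq:br2}
\end{gather}

Let $\mathfrak a\ne0$ be an ideal of $\g(m)$. Applying the $\pa_i$, we
see that $\mathfrak a\cap\g_{-1}\ne0$. If $\sum_ic_i=0$, then
$\sum_ic_ix_ip_i\in\g_0$. For this torus, the $g_I$ with $0<|I|<m$ have
distinct nonzero weights, while $z$ and $z^{1-m}\Pi$ have weight zero.
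Hence $\mathfrak a$ contains either some $g_I$ with $0<|I|<m$, or a
nonzero element $az+bz^{1-m}\Pi$.

In the second case we may assume $b\ne0$, by applying $\ad f_E$ if
necessary. Then $\ad f_{x_1}$ gives $g_{\{2,\dots,m\}}\in\mathfrak a$.
So in both cases $\mathfrak a$ contains some $g_I$ with
$I\ne\emptyset$, and by \eqref{eq:br2} it contains some $p_i$. Since
$\ad p_i$ is surjective on $\g(m)$, we get $\mathfrak a=\g(m)$.

The operator $\ad N$ commutes with $\ad h$, and it is nilpotent because
it raises the degree in the odd variables. So the $\g_j$ are the
generalized eigenspaces of $\ad f_E$. A closed ideal of $\hg(m)$
therefore contains the homogeneous components of its elements. If it is
nonzero, it contains the dense subalgebra $\g(m)$.
\end{proof}

\section{Comparison with the list}\label{sec:comparison}

In this section we separate the new algebras from the known ones by
looking at the elements that lie over the Euler vector field.

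\begin{definition}
Let $G$ be a linearly compact Lie superalgebra. An \emph{Euler pair of
rank $m$} for $G$ consists of a continuous surjective homomorphism
$\varphi\colon G_{\bar0}\to W_m$ and an element $e\in G_{\bar0}$ such
that $\varphi(e)=E$ and $\ad e$ is diagonalizable on $G$.
\end{definition}

\begin{lemma}\label{lem:list}
Let $G$ be in the list and let $m$ be even. If $G_{\bar0}$ has a
continuous surjective homomorphism onto $W_m$, then $G$ has an Euler
pair of rank $m$.
\end{lemma}

\begin{proof}
Let $G\subset W(a|b)$ be the defining embedding. Even vector fields
preserve the ideal generated by the odd variables, and this gives a
homomorphism $\pi\colon G_{\bar0}\to W_a$. The elements of $\ker\pi$
vanish at the origin, so $\ker\pi$ has a basis of neighborhoods of zero
made of open ideals. The same then holds for its continuous quotients,
so $W_m$ is not one of them. As $W_m$ is simple, the given surjection
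kills $\ker\pi$ and factors through $\pi(G_{\bar0})$.

The image $\pi(G_{\bar0})$ is read off from the definitions of the
series, and from \cite{CK2} for the exceptional algebras. It is $H_a$
for $H(a|b)$ and $K_a$ for $K(a|b)$. It is $S_a$ for $S(a|0)$,
$SHO(a|a)$, $SHO^\sim(a|a)$, $SKO(a|a+1;-1)$ and $E(5|10)$. In all
other cases it is $W_a$. These Lie algebras are simple, so $a=m$ and
$\pi(G_{\bar0})=W_m$. Since $m$ is even, only the following algebras
remain, and for each of them $(\pi,e)$ is an Euler pair:
\[
\begin{array}{ll}
W(m|b): & e=\sum_ix_i\pa_{x_i},\\[3pt]
S(m|b),\ b\ge1: &
 e=\sum_ix_i\pa_{x_i}+\frac mb\sum_j\xi_j\pa_{\xi_j},\\[3pt]
HO(m|m),\ KO(m|m+1): & e=\sum_i(x_i\pa_{x_i}-\xi_i\pa_{\xi_i}),\\[3pt]
SKO(m|m+1;\beta)=\fs(z^\kappa),\ \kappa\ne0:\quad &
 e=E-\frac m\kappa\,p_0,\\[3pt]
E(4|4): & e=E\in W_4=E(4|4)_{\bar0}.
\end{array}
\]
Indeed, in the first four lines $e$ acts diagonally on monomials. In
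the last line, the odd part is a module of $1$-forms twisted by a
density, on which $E$ also acts diagonally.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{th:main}
The simple linearly compact Lie superalgebras $\hg(m)$, for
$m=2,4,6,\dots$, are pairwise non-isomorphic, and none of them is
isomorphic to an algebra of the list. The algebra $G_B$, with $B$ as in
\eqref{eq:jordan}, is not isomorphic to an algebra of the list either.
\end{theorem}

\begin{proof}
We start with $G_B$, whose even part is $W_2$. If $(\varphi,e)$ were an
Euler pair of rank $2$, then $\varphi$ would be an automorphism of
$W_2$, and $e$ would have the form \eqref{eq:rudakov}. Then $e$ would
act by $-2B$ on the quotient $\CC^2$ of $\OO_2\ot\CC^2$ given by
evaluation at the origin. This operator is not diagonalizable. By Lemma
\ref{lem:list}, $G_B$ is not in the list.

Now let $G=\hg(m)=\fs(\sigma)$, with $Y=\OO_m$. Its even part consists
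of the $f_u$ with $u$ of odd degree in $p_1,\dots,p_m$. The bracket
\eqref{eq:schouten} lowers the degree in the odd variables by one.
Hence sending $f_u$ to the component of $u$ of degree one defines a
surjective homomorphism $\pi\colon G_{\bar0}\to W_m$ with nilpotent
kernel. In particular, $G$ determines $m$. By Lemma \ref{lem:list}, it
is enough to show that $G$ has no Euler pair of rank $m$.

Suppose that $(\varphi,e)$ is one. Then $\varphi$ kills $\ker\pi$, so
it differs from $\pi$ by an automorphism of $W_m$. By
\eqref{eq:rudakov},
\[
e=f_E+f_X+n,
\]
where the vector field $X$ vanishes to order at least $2$ and
$n\in\ker\pi$. The elements $N$, $f_X$ and $n$ lie in $F^1$. Hence, by
\eqref{eq:h},
\[
e=h+v,\qquad v\in\mathfrak u:=\fs'(\sigma)_{\bar0}\cap F^1 .
\]

We claim that we may assume $[h,v]=0$. Write $v=\sum_kv_k$ with
$[h,v_k]=kv_k$. Since $\mathfrak u$ is closed and stable under $\ad h$,
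each $v_k$ lies in $\mathfrak u$. Suppose that $v_k\in F^j$ for all
$k\ne0$, where $j\ge1$, and put $y=\sum_{k\ne0}k^{-1}v_k$. By Lemma
\ref{lem:D}(a), $\exp(\ad y)$ preserves both $\fs'(\sigma)$ and $G$.
Moreover,
\[
\exp(\ad y)\,e\equiv e+[y,h]=h+v_0\pmod{F^{j+1}} .
\]
The composition of these automorphisms for $j=1,2,\dots$ converges. It
takes $e$ to an element $h+v\in G$, with $v\in F^1$ and $[h,v]=0$,
whose adjoint action is still diagonalizable. This proves the claim.

On each finite-dimensional space $\g_k$, the operator $\ad(h+v)$ equals
$k+\ad v$. Here $\ad v$ is nilpotent, since it raises the principal
filtration. Therefore $\ad v=0$ on $G$. In particular, $v$ commutes
with the elements $p_1,\dots,p_m$ and $z$ of $G$. We have
\[
[p_i,v]=\pa_iv,\qquad [z,v]=-z\,\frac{\pa v}{\pa p_0},
\]
so $v$ involves neither the $x_i$ nor $p_0$. By \eqref{eq:eigen},
$[h,v]=-v$, and hence $v=0$. Thus $h\in G$, which contradicts
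\eqref{eq:h}.
\end{proof}

\begin{corollary}\label{cor:main}
Let $m\ge2$ be even.

\noindent (a) The simple $\ZZ$-graded Lie superalgebra $\g(m)$ has
finite growth and belongs to none of the four classes of the
conjectured classification.

\noindent (b) The derived algebra of $R_m^\vee$ is a finite simple Lie
$\CC[\pa_1,\dots,\pa_m]$-pseudo-superalgebra of rank $2^m$. Under the
bijection of Theorem \ref{th:triples}, it comes neither from a
finite-dimensional Lie superalgebra nor from an algebra of the list.
\end{corollary}

\begin{proof}
By \eqref{eq:grading}, the dimensions of the $\g_j$ grow polynomially
and are unbounded, which excludes the first three classes. Theorem
\ref{th:main} excludes the fourth. For (b), apply Theorem
\ref{th:triples} with $\dd'=\dd$ and $M=R_m$, using Proposition
\ref{prop:Cm} and Theorems \ref{th:simple} and \ref{th:main}.
\end{proof}

\section{Filtered deformations of $SKO(m|m+1;\beta)$}
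\label{sec:deformations}

In this section $m\ge2$ is arbitrary and $Y=\OO_m$. For a closed
subalgebra $G\subset\KK$, we denote by $\gr G\subset\gr\KK$ its
associated graded algebra for the principal filtration. We show that no
further algebras arise from the family $SKO$ in the way that $\hg(m)$
does.

\begin{theorem}\label{th:deformations}
Let $\kappa=m(1+\beta)/2$. Up to continuous automorphisms of $\KK$, the
closed subalgebras $G\subset\KK$ with $\gr G=\gr SKO(m|m+1;\beta)$ are
the following:
\begin{enumerate}
\item $\fs(z^\kappa)=SKO(m|m+1;\beta)$;
\item $\fs(z^{m+1}+p_0\Pi)\simeq SKO^\sim(m|m+1)$, if $m$ is odd and
$\beta=(m+2)/m$;
\item $\fs(z^m+\Pi)=\hg(m)$, if $m$ is even and $\beta=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $D\sigma=0$ and that $\sigma-z^\kappa\in P_\kappa$ is even
of positive order. Then $\fs(\sigma)=\sigma^{-1}z^\kappa\fs(z^\kappa)$,
so
\begin{equation}\label{eq:gr}
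\gr\fs(\sigma)=\gr\fs(z^\kappa).
\end{equation}
By \eqref{eq:SKO}, the three algebras have the required property.

Conversely, let $\gr G=\gr\fs(z^\kappa)$, and put $G_{(0)}=G\cap F^0$.
Each $P_\lambda$ is a free module of rank one over the local
superalgebra $P_0$, whose maximal ideal we denote by $\fm$. By
\eqref{eq:rho}, $G$ acts on $P_\lambda$ through the first order
operators $\rho_f$. Their symbols form a transitive algebra of vector
fields with isotropy $G_{(0)}$, because $G+F^0=\KK$. Hence Taylor
expansion gives an isomorphism of $G$-modules
\[
P_\lambda\simeq
\Hom_{U(G_{(0)})}\big(U(G),\,P_\lambda/\fm P_\lambda\big).
\]
An element of $G_{(0)}$ acts on $P_\kappa/\fm P_\kappa$ through its
class modulo $F^1$, and this class is represented by an element that
kills $z^\kappa$. So this one-dimensional module is trivial, and there
is an even $G$-invariant $\sigma\in z^\kappa+\fm P_\kappa$. The element
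$D\sigma$ is also invariant. It is odd, so it lies in
$\fm P_{\kappa-1}$, and therefore it is zero.

Thus $G\subset\fs'(\sigma)$. Since $\gr G$ is perfect, $[G,G]$ is dense
in $G$, and Lemma \ref{lem:D}(a) gives $G\subset\fs(\sigma)$. By
\eqref{eq:gr}, $G=\fs(\sigma)$.

It remains to normalize $\sigma$. Its component of order $j\ge1$ is
killed by $D$. By Lemma \ref{lem:D}(c), this component is the sum of an
element of $\CC\,\Pi\oplus\CC\,p_0\Pi$ and an element $D(fz^\kappa)$
with $f\in\KK_{\bar0}\cap F^j$. The operator $\exp(-\rho_f)$ removes
the second summand and does not change the terms of lower order. By
\eqref{eq:rho}, it corresponds to the automorphism $\exp(-\ad f)$ of
$\KK$. Doing this for $j=1,2,\dots$, we reach
\[
\sigma=z^\kappa+c\,\Pi+c'p_0\Pi .
\]
Since $\sigma$ is even and of weight $\kappa$, we can have $c\ne0$ only
if $\kappa=m$ is even, and $c'\ne0$ only if $\kappa=m+1$ is even. In
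either case, rescaling $z$ and $\sigma$ makes the coefficient equal
to $1$.
\end{proof}

\begin{remark}
In $SKO(m|m+1;1)$, the element $h$ spans the center of the even part
$\mathfrak{gl}_m$ of the component of principal degree zero. The proof
of Theorem \ref{th:main} shows that $h$ has no diagonalizable lift to
$\hg(m)$. So the third algebra of Theorem \ref{th:deformations} cannot
be found by any argument that splits the filtration equivariantly under
the whole of $\mathfrak{gl}_m$.
\end{remark}

\end{document}
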